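\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Ric}{Ric}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\Lie}{\mathsf{L}}
\newcommand{\eps}{\varepsilon}
\title[The Yamabe Problem with Corners]{The Yamabe Problem for Manifolds with Non-Obtuse Corners}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 53C18, 53C21; Secondary 58J32.}

\begin{document}

\begin{abstract}
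This paper solves the Yamabe problem on compact manifolds with corners whose dihedral angles are constant and at most $\pi/2$, in every dimension $n\geq3$ and for corners of every codimension. The main step is to show that the Yamabe constant is strictly smaller than that of each tangent cone, except on the spherical models. The bound $\pi/2$ is sharp: there are convex Euclidean domains with constant angles exceeding it by arbitrarily little on which the equation has no solution. A sharp inequality follows for the total curvature in the conformal Gauss-Bonnet formula for four-manifolds with corner.
\end{abstract}

\maketitle

\section{Introduction}

The solution of the Yamabe problem \cite{Y60,T68,A76,S84} provided every conformal class on a closed manifold with a metric of constant scalar curvature. Escobar \cite{E92} posed the problem for manifolds with boundary, asking also that the boundary be minimal, and solved it in most cases. The others were treated by Brendle and Chen \cite{BC14}, using the positive mass theorem, and by Mayer and Ndiaye \cite{MN17}.

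In dimension four, Yamabe metrics turn the Gauss-Bonnet formula into an inequality. This is how Gursky \cite{G99} bounded the total $Q$-curvature, a bound that underlies the sphere theorem of \cite{CGY03}. Chang and Qing \cite{CQ97} extended the conformal form of the Gauss-Bonnet formula to manifolds with boundary. McKeown \cite{M20} extended it to manifolds with corner, with the aim of carrying four-dimensional conformal geometry over to that setting, and a fourth-order problem on the half-ball was then studied in \cite{CLMNY}. But the Yamabe metrics on which so much of the closed theory rests have not, to our knowledge, been available in the presence of corners.

Existence should not be taken for granted. Akutagawa, Carron, and Mazzeo \cite{ACM14} showed that on a stratified space a minimizer exists when the Yamabe constant is strictly less than those of all the tangent cones. They also pointed out that the Aubin-Schoen theorem, which supplies this strict inequality, fails in their setting: Viaclovsky \cite{V10} had found orbifolds with no solution. (See also \cite{AM19,FMM25}.) Nor do corners reduce to the smooth case by reflection. Even when the angles are submultiples of $\pi$, the reflected metric is in general only Lipschitz, and one needs a solution with the symmetry of the reflections.

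In this paper we prove the Aubin-Schoen theorem for corners with constant non-obtuse angles, and show that no larger bound on the angles will do.

To state the results, let $(X^n,g)$, $n\geq3$, be a compact connected Riemannian manifold with corners, with $g$ smooth up to the boundary. We suppose that $\partial X$ is nonempty and is the union of embedded faces $M_1,\dots,M_m$, which need not be connected. Thus a point lying on exactly $l$ faces has a neighborhood diffeomorphic to $[0,\infty)^l\times\R^{n-l}$. Put $\Sigma=\bigcup_{i<j}M_i\cap M_j$. As in \cite{M20}, $\mu$ (or $\mu_i$ on $M_i$) is the inward unit normal, and $L$ and $H=\tr L$ are the second fundamental form and mean curvature, positive for a ball. The dihedral angle along $M_i\cap M_j$ is defined by $\cos\theta_{ij}=-\langle\mu_i,\mu_j\rangle$, and is conformally invariant. We say that $X$ has \emph{constant non-obtuse angles} if each $\theta_{ij}$ takes a single value in $(0,\pi/2]$ on the whole of $M_i\cap M_j$.

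With $a=\frac{4(n-1)}{n-2}$ and $q=\frac{2n}{n-2}$, define
\[
E_g(u)=\int_X\left(a|du|^2+Ru^2\right)+2\int_{\partial X}Hu^2,\qquad Y(X,g)=\inf_{0\neq u\in H^1}\frac{E_g(u)}{\|u\|_q^2}.
\]
Both are conformally invariant in the usual sense. The critical points of the quotient are the weak solutions of
\begin{equation}\label{yam}
-a\Delta u+Ru=\kappa u^{q-1}\ \text{ in }X,\qquad a\,\mu(u)=2Hu\ \text{ on }\partial X,
\end{equation}
with $\kappa$ constant. This says that $u^{4/(n-2)}g$ has scalar curvature $\kappa$ and minimal faces.

For $p\in X$, let $\cC_p\subset T_pX\cong\R^n$ be the tangent cone, and define
\[
S_p=(\cC_p\times\R)\cap S^n,\qquad Y_p=n(n-1)\vol(S_p)^{2/n}.
\]
So $S_p$ is a hemisphere at a smooth boundary point, and a lune at a corner of codimension two. Stereographic projection identifies $S_p$ with $\cC_p\cup\{\infty\}$. The sharp Sobolev inequality on convex cones \cite{LPT88} says that $Y(S_p)=Y_p$, and concentrating its extremals at $p$ gives $Y(X,g)\leq Y_p$.

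Our results are as follows.

\begin{theorem}\label{strict}
Suppose that $(X,g)$ has constant non-obtuse angles, and let $p\in X$. Then $Y(X,g)<Y_p$ unless $(X,g)$ is conformally diffeomorphic to $S_p$.
\end{theorem}

\begin{theorem}\label{exist}
If $(X,g)$ has constant non-obtuse angles, then $Y(X,g)$ is attained by a function $u$ that is positive and H\"older continuous on $X$ and smooth on $X\setminus\Sigma$. The metric $u^{4/(n-2)}g$ has constant scalar curvature and minimal faces.
\end{theorem}

\begin{theorem}\label{sharp}
For every $n\geq3$ and $\eps>0$, there is a compact convex manifold with corners $X\subset\R^n$, with constant dihedral angles less than $\pi/2+\eps$, on which \eqref{yam} has no positive weak solution $u\in H^1(X)$ for any $\kappa$.
\end{theorem}

In the setting of \cite{M20}, where $n=4$ and there are two faces, the Gauss-Bonnet formula reads
\begin{equation}\label{gb}
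\begin{gathered}
4\pi^2\chi(X)=\frac18\int_X|W|^2+\int_{\partial X}\mathcal L+\oint_\Sigma G+\mathcal T,\\
\mathcal T=\frac12\int_XQ+\int_{\partial X}T+\oint_\Sigma U.
\end{gathered}
\end{equation}
Here $\mathcal L$ and $G$ are pointwise conformal invariants, $T$ is the Chang-Qing curvature, and $U$ is McKeown's corner curvature. In particular $\mathcal T$ is conformally invariant. We obtain the following form of Gursky's inequality.

\begin{corollary}\label{gursky}
Let $(X^4,g)$ have two faces, meeting along $\Sigma\neq\emptyset$ at a constant angle $\theta\leq\pi/2$. Suppose that $Y(X,g)\geq0$ and that the faces are totally geodesic for some smooth metric in $[g]$. Then
\[
\mathcal T\leq4\pi\theta+2\pi(\pi-\theta)\chi(\Sigma),
\]
with equality if and only if $X$ is conformally diffeomorphic to the round lune of angle $\theta$.
\end{corollary}

All four results are proved in Section \ref{proofs}. Theorem \ref{strict} has a local part and a global part. The local part is a stability inequality for $S_p$, which forces $g$ to be conformally flat to high order at $p$ if $Y(X,g)=Y_p$. The idea of correcting a test function by a transverse-traceless decomposition is Brendle's \cite{B07,BC14}. At a corner the decomposition loses regularity unless the angles are non-obtuse.

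The global part is a positive mass theorem. It is related to dihedral rigidity \cite{B24,Bi26,DR26}, and we adapt the smoothing of corners in \cite{B24}. The difference is that $X$ may have faces with no counterpart in $\cC_p$, and these are controlled by non-obtuseness. To avoid assumptions on spin or dimension, we use the comparison theorem of Wang, Wang, Xie, and Zhu \cite{WWXZ26}, quoted as Theorem \ref{wwxz} below. We do not treat angles that vary along the corner.

\section{Background and Proof}

\subsection{The First Variation Formula}
The Laplacian is a negative operator, $g_E$ is the Euclidean metric, $\Lie$ is the Lie derivative, and $\top$ denotes the part tangent to a face. We fix a smooth function $\chi$ with values in $[0,1]$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. A \emph{non-obtuse cone} is a set $\cC=\{x:\langle x,\mu_i\rangle\geq0,\ i\in I\}$, where the $\mu_i$ are independent unit vectors and $\langle\mu_i,\mu_j\rangle\leq0$ for $i\neq j$. Its \emph{spine} is the intersection of its faces. On a cone of dimension $n\geq3$ we have Hardy's inequality
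\[
\int_{\cC}|x|^{-2}v^2+\int_{\partial\cC}|x|^{-1}v^2\leq C\int_{\cC}|dv|^2
\]
for compactly supported $v$.

A manifold with corners is a Lipschitz domain, so the Sobolev and trace inequalities and the De Giorgi-Nash-Moser theory apply. In particular a nonzero nonnegative weak solution of \eqref{yam} is positive, H\"older continuous, and smooth off $\Sigma$. Since the corners are convex, a weak solution of the Neumann problem with right side in $L^2$ lies in $H^2$ \cite{MTV05}.

We will often cut off near $\Sigma$. Let $x_i$ be a defining function for $M_i$, and $r_{ij}=(x_i^2+x_j^2)^{1/2}$. For small $\delta>0$, choose a smooth $\zeta$ that vanishes near $0$, equals $1$ on $[\delta,\infty)$, and satisfies $0\leq\zeta'(r)\leq\delta/(r|\log r|)$. Put $\eta_\delta=\prod_{i<j}\zeta(r_{ij})$. The logarithmic Hardy inequality in the two variables $x_i,x_j$ gives, on compact sets,
\begin{equation}\label{cut}
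\|v\,d\eta_\delta\|_{L^2}\leq C\delta\|v\|_{H^1}.
\end{equation}

Under a variation $\dot g=h$ we have the standard formulas
\begin{equation}\label{lin}
\begin{aligned}
\dot R&=\dv(\dv h-d\tr h)-\langle\Ric,h\rangle,\\
2\dot H&=(\dv h-d\tr h)(\mu)+\dv_{\partial X}h(\mu)^\top-\langle L,h\rangle.
\end{aligned}
\end{equation}
Call $h$ \emph{tame} if, at each point of each $M_i\cap M_j$, its restriction to the plane spanned by $\mu_i,\mu_j$ is a multiple of the metric. Integrating the term $\dv_{\partial X}h(\mu)^\top$ over $M_i$ produces corner integrals of $h(\mu_i,\nu)$, where $\nu$ is the normal to $M_i\cap M_j$ in $M_i$. These vanish for tame $h$, and in that case
\begin{equation}\label{first}
\frac{d}{dt}E_{g}(1)=-\int_X\langle\Ric-\tfrac12Rg,h\rangle-\int_{\partial X}\langle L-Hg^\top,h\rangle.
\end{equation}
Now fix $g_0$, and use it to raise indices. The metrics with $g^{-1}=g_0^{-1}-h$ and $h$ tame form an open subset of an affine space. On each conormal plane of a corner their inverses are proportional to $g_0^{-1}$. So they all have the same angles, and \eqref{first} holds along every path among them.

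Finally, we record the comparison theorem. We write $|dF|_{\tr}$ for the sum of the singular values of $dF$.

\begin{theorem}[{\cite[Theorem 2.1]{WWXZ26}, compact case}]\label{wwxz}
Let $\Omega^n$ be a compact connected oriented Riemannian manifold with smooth boundary and $R>0$. If $F:\partial\Omega\to S^{n-1}$ is smooth and $H>|dF|_{\tr}$ everywhere, then $\deg F=0$.
\end{theorem}

For $n\leq4$ this was proved earlier in \cite[Section 3]{WWZ24}. We use it only in Proposition \ref{pmt}.

\subsection{The Second Variation Formula}
We begin with a regularity lemma. Its induction on faces is modeled on the treatment of the scalar Neumann problem by Edelen and Li \cite{EL22}.

Let $\cC\subset\R^N$ be a non-obtuse cone, $N\geq3$. Call an $\R^N$-valued $H^1$ function $\Psi$ \emph{tangent} if $\langle\Psi,\mu_i\rangle=0$ on the $i$th face for each $i$. Call it \emph{harmonic} if it is also critical for $\int|d\Psi|^2$ under compactly supported tangent variations. A harmonic function extends by reflection across the interior of each face, and so is smooth off $\Sigma$.

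\begin{lemma}\label{lip}
If $x\in\cC\setminus\Sigma$ and $\Psi$ is harmonic on $\cC\cap B_r(x)$, then
\[
|d\Psi(x)|^2\leq Cr^{-N}\int_{\cC\cap B_r(x)}|d\Psi|^2,
\]
where $C$ depends only on $\cC$.
\end{lemma}

\begin{proof}
We use induction on the number $l$ of faces. For $l\leq1$ the lemma follows by reflection, so let $l\geq2$. Expanding in eigenfunctions on $\cC\cap S^{N-1}$ writes a harmonic function near a point of the spine as an orthogonal sum of homogeneous ones, of degrees $\alpha\geq0$. We claim that no degree lies in $(0,1)$.

Suppose that $\Psi\neq0$ has such a degree. By difference quotients, its derivatives along the spine are harmonic. They have negative degree, so they vanish, and $\Psi$ is a function on a cone in $\R^l$.

If $l=2$, this cone is a sector $0\leq\varphi\leq\theta$. The components of $\Psi$ along the spine satisfy the Neumann condition and have degrees $j\pi/\theta$. The other two, combined into a complex function, have angular eigenfunctions $e^{i(1+j\pi/\theta)\varphi}$ and degrees $|1+j\pi/\theta|$, $j\in\mathbb Z$. As $\pi/\theta\geq2$, none of these is in $(0,1)$.

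If $l\geq3$, then $|d\Psi|$ is locally bounded away from $0\in\R^l$ by the inductive hypothesis. Off $\Sigma$ it is a weak subsolution of the Neumann problem, by reflection. Since it is locally bounded and $\|d\eta_\delta\|_{L^2}\to0$, it is a subsolution everywhere away from $0$. Testing with radial functions shows that $|x|^{\alpha-1}$ is subharmonic on $\R^l\setminus\{0\}$. This is false because $2-l<\alpha-1<0$, and the claim is proved.

It follows that $t^{-N}\int_{\cC\cap B_t(y)}|d\Psi|^2$ is nondecreasing in $t$ for $y$ in the spine. Let $y$ be the point of the spine nearest to $x$, and $t=|x-y|$. For a fixed $c>0$, the ball $B_{ct}(x)$ misses some face, so the inductive hypothesis applies in it. If $t\geq r/10$, this already gives the lemma. Otherwise it bounds $|d\Psi(x)|^2$ by a multiple of the mean of $|d\Psi|^2$ over $B_{2t}(y)$, and hence of the mean over $B_{r/2}(y)$.
\end{proof}

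For the rest of this subsection, $\cC\subset\R^n$ is a non-obtuse cone and $S=(\cC\times\R)\cap S^n$, with its round metric $g_0$. Let $\mathcal V$ be the space of $H^1$ vector fields on $S$ that are tangent to the faces.

\begin{lemma}\label{htwo}
The eigenfields of the form $\int_S|\nabla V|^2$ on $\mathcal V$ lie in $H^2(S)$.
\end{lemma}

\begin{proof}
Consider the componentwise Laplacian on tangent functions $\Psi:S\to\R^{n+1}$. Its eigenfunctions extend to homogeneous harmonic functions on $\cC\times\R$, so they are Lipschitz by Lemma \ref{lip}. Let $\Psi$ be a finite sum of them. By reflection, $|d\Psi|^2$ satisfies the Neumann condition off $\Sigma$. So Bochner's formula gives
\[
\int\eta_\delta^2|\nabla^2\Psi|^2\leq-\int\eta_\delta^2\langle d\Psi,d\Delta\Psi\rangle+2\int\eta_\delta|d\eta_\delta||d\Psi||\nabla^2\Psi|.
\]
Letting $\delta\to0$, we get $\|\nabla^2\Psi\|_{L^2}\leq\|\Delta\Psi\|_{L^2}$. Thus the domain of this Laplacian is contained in $H^2$.

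Now let $V\in\mathcal V$ have eigenvalue $\lambda$, and regard it as $\R^{n+1}$-valued. Any tangent $\Psi$ is $V'+\phi x$, with $V'\in\mathcal V$, $\phi\in H^1$, and $x$ the position vector. A direct computation gives
\[
\int\langle dV,d\Psi\rangle=\int\big((\lambda+1)\langle V,V'\rangle+2\phi\dv V\big).
\]
This is bounded by $C\|\Psi\|_{L^2}$, so $V$ is in the domain.
\end{proof}

By \eqref{first}, $g_0$ is a critical point of
\[
\mathcal F(g)=E_g(1)-(n-1)(n-2)\vol(S,g)
\]
among the metrics $g^{-1}=g_0^{-1}-h$ with $h$ smooth and tame. Let $B$ be the Hessian. It is symmetric, and if $A=\Ric-(n-1)g$ and dots denote variation in the direction $h$, then
\begin{equation}\label{hess}
B(h,k)=-\int_S\langle\dot A,k-\tfrac12(\tr k)g_0\rangle-\int_{\partial S}\langle\dot L-\dot Hg_0^\top,k\rangle.
\end{equation}
Put $\ell_h(\phi)=B(h,\phi g_0)$. By \eqref{lin},
\begin{equation}\label{ell}
\begin{aligned}
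\tfrac2{n-2}\ell_h(\phi)&=\int_S\dot R\phi+2\int_{\partial S}\dot H\phi\\
&=-\int_S\big(\langle\dv h-d\tr h,d\phi\rangle+(n-1)\phi\tr h\big)+\int_{\partial S}\phi\dv_{\partial S}h(\mu)^\top.
\end{aligned}
\end{equation}
So $\ell_h$ is a bounded functional on $H^1$. Also,
\[
b(f,\phi):=B(fg_0,\phi g_0)=\tfrac{(n-1)(n-2)}2\int_S\big(\langle df,d\phi\rangle-nf\phi\big).
\]
Let $\cG$ be the $L^2$ closure of the tensors $\Lie_Vg_0+\phi g_0$ with $V\in\mathcal V$ and $\phi\in L^2$. Let $h^{TT}$ be the orthogonal projection of $h$ onto $\cG^\perp$. It is trace-free and divergence-free.

\begin{proposition}\label{stab}
For every smooth tame $h$ there is an $f\in H^1(S)$ such that $\|f\|_{H^1}\leq C\|\ell_h\|_{(H^1)^*}$, $\int_S\tr(h-fg_0)=0$, and
\[
B(h,h)-2\ell_h(f)+b(f,f)\leq-\tfrac12\|h^{TT}\|_{H^1}^2.
\]
Here $C$ depends only on $S$.
\end{proposition}

\begin{proof}
The form $b$ is Fredholm on $H^1$; let $\mathcal K$ be its kernel. We will show that $\ell_h$ vanishes on $\mathcal K$. There is then a unique $f\perp\mathcal K$ with $b(f,\cdot)=\ell_h$, and it satisfies the norm bound. The equation $b(f,1)=\ell_h(1)$ is the trace condition. What remains to be proved is
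\begin{equation}\label{goal}
B(h,h)-b(f,f)\leq-\tfrac12\|h^{TT}\|_{H^1}^2.
\end{equation}

Let $\cH$ be the space of $H^1$ symmetric tensors with $h(\mu)^\top=0$ on the faces. Let $\cH_0$ consist of its smooth elements supported off $\Sigma$; by \eqref{cut}, these are dense. On the unit sphere,
\[
\dot A=\tfrac12\nabla^*\nabla h+h-(\tr h)g_0+\operatorname{sym}\nabla(\dv h-\tfrac12d\tr h),
\]
and $\dot L=-\frac12(\nabla_\mu h)^\top$ if $h(\mu)^\top=0$. Suppose that $h,k\in\cH$ are smooth off $\Sigma$ and that one of them is supported off $\Sigma$. Integrating the first term of \eqref{hess} by parts produces the boundary integrand $\langle\dot L-\dot Hg_0^\top,k\rangle$, which cancels the second term. We find that \eqref{hess} equals $B_0(h,k)$, where $B_0$ is the bounded symmetric form on $\cH$ with
\[
B_0(h,h)=\int_S\Big(-\tfrac12|\nabla h|^2+\tfrac14|d\tr h|^2+|\dv h-\tfrac12d\tr h|^2-|h|^2-\tfrac{n-3}2(\tr h)^2\Big).
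\]

\emph{First suppose that $h\in\cH_0$.} Consider the Lichnerowicz Laplacian $\Delta_L=\nabla^*\nabla+2n-2g_0\tr$, with form domain $\cH$. Let $V$ be an eigenfield as in Lemma \ref{htwo}. It extends smoothly by reflection across the faces off $\Sigma$, and it lies in $H^2$, so $\Lie_Vg_0\in\cH$. Since $\Delta_L\Lie_Vg_0=\Lie_{(\nabla^*\nabla+n-1)V}g_0$, the tensor $\Lie_Vg_0$ satisfies the weak eigenvalue equation when tested against $\cH_0$, and hence against $\cH$. By diffeomorphism invariance \eqref{hess} vanishes for $h=\Lie_Vg_0$, so in the same way $B_0(\Lie_Vg_0,\cdot)=0$ on $\cH$. Also, $\phi g_0$ is an eigentensor when $\phi$ is a Neumann eigenfunction.

Thus $\cG$ is the closed span of a family of eigentensors of $\Delta_L$. By the spectral theorem $h^{TT}\in\cH$, and
\[
h=h^{TT}+\lim_j(\Lie_{V_j}g_0+f_jg_0)\quad\text{in }H^1,
\]
where the $V_j$ and $f_j$ are finite sums of eigenfields and eigenfunctions. The formula for $B_0$ shows that $B_0(h^{TT},\phi g_0)=0$. Hence $b(f_j,\cdot)\to\ell_h$ in $(H^1)^*$. So $\ell_h$ vanishes on $\mathcal K$, $f_j\to f$ modulo $\mathcal K$, and
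\[
B(h,h)-b(f,f)=B_0(h^{TT},h^{TT})=-\int_S\big(\tfrac12|\nabla h^{TT}|^2+|h^{TT}|^2\big).
\]

\emph{Next suppose only that $h$ is supported off $\Sigma$.} Choose a smooth $V$ supported off $\Sigma$, with $V=0$ and $\nabla_\mu V=-h(\mu)^\top$ on the faces. Then $h+\Lie_Vg_0\in\cH_0$. Adding $\Lie_Vg_0$ does not change $B(h,h)$, $\ell_h$, or $h^{TT}$, so the first case applies.

\emph{Finally let $h$ be smooth and tame}, and write $\eta=\eta_\delta$. In \eqref{hess}, the operator acting on $h$ has order two in the interior and order one on the boundary. Taking its double commutator with $\eta$ and using the symmetry of $B$, we get
\[
B(\eta h,\eta h)=B(h,\eta^2h)+O\big(\|d\eta\|_{L^2}^2\big)\longrightarrow B(h,h).
\]
We claim also that $\ell_{\eta h}\to\ell_h$ in $(H^1)^*$. As $\eta h\to h$ in $H^1$, it suffices by \eqref{ell} to show that $h(\mu,\nabla^\top\zeta(r_{ij}))\to0$ in $L^2$ on each face. On a face other than $M_i$ and $M_j$, this holds because $\{r_{ij}=0\}$ has codimension two in the face. On $M_i$, tameness gives $h(\mu_i,\nabla^\top x_j)=O(r_{ij})$, and $r\zeta'(r)\leq\delta$. The face $M_j$ is the same, so the claim holds.

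Therefore $\ell_h$ vanishes on $\mathcal K$, and the functions $f$ belonging to $\eta h$ converge in $H^1$ to the one belonging to $h$. Since $(\eta h)^{TT}\to h^{TT}$ in $L^2$, lower semicontinuity gives \eqref{goal}.
\end{proof}

\subsection{The Mass}
In this subsection $(Z^n,g)$ is a connected manifold with corners, with constant non-obtuse angles. Outside a compact set, $Z$ is identified with $\cC\cap\{|z|>1\}$ for a non-obtuse cone $\cC$. The faces of this end lie in distinct faces $M_i$, $i\in I\neq\emptyset$, and the other faces of $Z$ are compact. We assume that on the end
\[
g^{-1}=g_E^{-1}-\gamma,\qquad\gamma\text{ tame},\qquad|\partial^j\gamma|=O(|z|^{-k-j})\ \ (j\leq2),\qquad2k>n-2.
\]
Let $\cD$ be the completion of $C_c^\infty(Z)$ in the norm $\|dv\|_{L^2}$. We assume also that $E_g$ is coercive on $\cD$.

We define the mass variationally, in the spirit of \cite{HH16}. For large $r$, let $g_r$ be obtained from $g$ by replacing $\gamma$ with $\chi(|z|/r)\gamma$. Put
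\[
\cM(g)=\inf_{v\in\cD}\ \lim_{r\to\infty}E_{g_r}(1+v).
\]
To see that the limit exists, note that for $r'>r$ the part of $E_{g_{r'}}(1)-E_{g_r}(1)$ linear in $\gamma$ vanishes, by \eqref{first} at $g_E$. The rest is $O(r^{n-2-2k})$. By Hardy's inequality, the parts of $E_{g_r}(1+v)$ that are linear and quadratic in $v$ converge in norm on $\cD$. It follows also that the infimum is attained and that $\cM(g_r)\to\cM(g)$. The quantity $\cM$ plays the role of the \emph{negative} of the ADM mass.

\begin{proposition}\label{pmt}
If $Z$ is orientable, then $\cM(g)\leq0$.
\end{proposition}

\begin{proof}
We may replace $g$ by $g_r$, and so assume that $g=g_E$ outside a compact set. Suppose that $\cM(g)>0$. We will contradict Theorem \ref{wwxz}.

\emph{A map to the sphere.} Let $J$ be a subset of $I$, or a set of indices whose faces have a common point. Let $K_J$ be the simplicial cone spanned by unit vectors $e_i$, $i\in J$, with $\langle e_i,e_j\rangle=-\cos\theta_{ij}\leq0$. Because the angles are constant, $K_{J'}$ is naturally a face of $K_J$ for $J'\subset J$. We identify $K_I$ with the cone in $\R^n$ spanned by the normals of $\cC$.

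Let $\pi:K_J\to K_{J\cap I}$ be the nearest point projection. We claim that these maps agree on common faces. Let $\xi=\sum t_ie_i\in K_{J'}$, and let $y=\sum s_ie_i$ be its projection to $K_{J'\cap I}$. Put $y'=\sum(s_i-t_i)_+e_i$. Then $\langle\xi-y,y'\rangle=0$, since $\xi-y\perp e_i$ whenever $s_i>0$. But $\xi-y+y'$ is a nonnegative combination of vectors $e_i$ not occurring in $y'$, so $\langle\xi-y,y'\rangle\leq-|y'|^2$. Thus $y'=0$, and $\xi-y$ is a nonnegative combination of the $e_i$, $i\in J'$. Hence $\langle\xi-y,e_j\rangle\leq0$ for $j\in J\setminus J'$, which shows that $y$ is also the projection of $\xi$ to $K_{J\cap I}$.

Fix a unit vector $e$ in the interior of $\cC$. With $y=\pi\xi\in\R^n$, define
\[
\Phi(\xi)=y-\langle y,e\rangle e+\big(\langle y,e\rangle^2+|\xi-y|^2\big)^{1/2}e.
\]
Since $\pi$ is the projection onto a convex cone, $\xi\mapsto(y,\xi-y)$ preserves norms and is $1$-Lipschitz. So $\Phi$ preserves norms and is $1$-Lipschitz on each $K_J$. It is the identity on $K_I$, and $\langle\Phi,e\rangle\geq0$.

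\emph{Smoothing.} Choose defining functions $x_i$ with $|dx_i|=1$ on $M_i$. Far out in the end, we take $x_i=\langle z,\mu_i\rangle$ for $i\in I$ and $x_i=1$ otherwise. Let $\phi\geq0$ be a smooth convex function with $\phi(0)=1$, which vanishes exactly on $[2,\infty)$. For large $\lambda$, put
\[
\Omega_\lambda=\Big\{\sum_i\phi(\lambda x_i)+\phi(\lambda+2-|z|)\leq1\Big\},
\]
where the last term is taken to be zero off the end. This is a smooth compact connected domain in $Z$. In the Euclidean region it coincides with a convex body.

On the part of $\partial\Omega_\lambda$ where the last term vanishes, put
\[
t_i=-\phi'(\lambda x_i),\qquad\xi=\sum t_i\nabla x_i,\qquad\bar\xi=\sum t_ie_i,\qquad F=\Phi(\bar\xi/|\bar\xi|).
\]
Only the \emph{active} indices, those with $x_i\leq2/\lambda$, contribute. They form a set $J$ as above, and for them $\langle\nabla x_i,\nabla x_j\rangle=\langle e_i,e_j\rangle+O(1/\lambda)$. The length $|\xi|$ is bounded below, and $\xi/|\xi|$ is the inward normal. Let $e_i^\perp$ be the part of $e_i$ orthogonal to $\bar\xi$. Differentiating, we find
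\[
H=\frac\lambda{|\xi|}\sum\phi''(\lambda x_i)|\nabla^\top x_i|^2+O(1)
\]
and, almost everywhere,
\[
|dF|_{\tr}\leq\beta:=\frac\lambda{2|\bar\xi|}\sum\phi''(\lambda x_i)\big(|\nabla^\top x_i|^2+|e_i^\perp|^2\big).
\]
Since $|\xi|=|\bar\xi|+O(1/\lambda)$ and $|\nabla^\top x_i|^2=|e_i^\perp|^2+O(1/\lambda)$, the function $H-\beta$ is bounded independently of $\lambda$. Where only one index is active, $\partial\Omega_\lambda$ coincides with a face of $Z$, and $\beta=0$.

Far out in the end, $F$ is the inward Gauss map of a convex body and $\beta=H=|dF|_{\tr}$. We use this description to extend $F$ and $\beta$ to the rest of $\partial\Omega_\lambda$. The value $-e$ is then taken only at $z=(\lambda+2)e$, where the boundary is a round sphere. So $\deg F=\pm1$.

\emph{Positivity.} We claim that for large $\lambda$ the form
\[
E_\lambda(u)=\int_{\Omega_\lambda}\big(a|du|^2+Ru^2\big)+2\int_{\partial\Omega_\lambda}(H-\beta)u^2
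\]
is positive definite. Its zeroth-order terms are supported in a fixed compact set $Z_0=Z\setminus\{|z|>r_0\}$. If the claim fails, there are functions $u_\lambda$, with $\lambda\to\infty$, such that $E_\lambda(u_\lambda)\leq0$ and $\|u_\lambda\|_{H^1(\Omega_\lambda\cap Z_0)}=1$. The domains $\Omega_\lambda\cap Z_0$ are uniformly Lipschitz, so the $u_\lambda$ have bounded Dirichlet energy, and their traces there are bounded in $L^{2(n-1)/(n-2)}$. A subsequence converges weakly on compact sets to some $u$.

The part of $\partial\Omega_\lambda\cap Z_0$ with two or more active indices has area $O(1/\lambda)$, so by H\"older's inequality it contributes $o(1)$. Hence the zeroth-order terms of $E_\lambda(u_\lambda)$ converge to those of $E_g(u)$, and $E_g(u)\leq0$. Moreover $u\neq0$, as otherwise $\|du_\lambda\|_{L^2}\to0$, contrary to the normalization. Having finite Dirichlet energy, $u$ is a constant plus an element of $\cD$. If the constant is zero, this contradicts coercivity; if not, it contradicts $\cM(g)>0$. The claim follows.

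Fix such a $\lambda$, and choose $\tau>0$ so that $E_\lambda$ remains positive definite when $\beta$ is replaced by $\beta+\tau$. The trace norm is convex, so we may mollify $F$ to a smooth homotopic map with $|dF|_{\tr}<\beta+\tau$. Let $u>0$ be the first eigenfunction of the modified form. Then $u^{4/(n-2)}g$ has positive scalar curvature and mean curvature $u^{-2/(n-2)}(\beta+\tau)$. The trace norm of $dF$ is multiplied by the same factor $u^{-2/(n-2)}$, so Theorem \ref{wwxz} is contradicted.
\end{proof}

\begin{proposition}\label{rigid}
If $Z$ is orientable and $\cM(g)=0$, then $Z$ is conformally diffeomorphic to $\cC$.
\end{proposition}

\begin{proof}
Let $u=1+v$ attain $\cM(g)$. We may replace $u$ by $|u|$, so $u$ is positive and continuous, and smooth off $\Sigma$. Local estimates on large annuli show that $u\to1$ at infinity. Put $\tilde g=u^{4/(n-2)}g$.

Let $h$ be compactly supported off $\Sigma$. For small $t$, Proposition \ref{pmt} gives $\cM(g+th)\leq0=\cM(g)$. The left side is the minimum of a smooth family of coercive quadratic functionals. So it is differentiable in $t$, and its derivative at $t=0$ is that of $E_{g+th}(u)$. This derivative vanishes for every $h$. By \eqref{first}, $\tilde g$ is Ricci-flat with totally geodesic faces off $\Sigma$.

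The function $\sigma=u^{-2/(n-2)}$ is therefore an Einstein scale. This means that $(\sigma,d\sigma,\Delta\sigma)$ is parallel for a linear connection determined by $g$, the tractor connection \cite{BEG94}. That connection is smooth up to the corners, so $\sigma$ and $\tilde g$ are smooth on all of $Z$. Thus $(Z,\tilde g)$ is complete, Ricci-flat, and locally convex, and its shortest paths are geodesics. Large balls have volume asymptotic to $\vol(\cC\cap B_r)$.

Suppose that there is a nonempty compact face $M_i$. Let $\xi$ be the initial velocity of a shortest geodesic from $M_i$ to a point of $Z$. For each other face $M_j$ through its foot,
\[
\langle\xi^\top,\mu_j\rangle=\langle\xi,\mu_j\rangle-\langle\xi,\mu_i\rangle\langle\mu_i,\mu_j\rangle\geq0.
\]
So $\xi^\top$ lies in the tangent cone of $M_i$, and minimality forces $\xi^\top=0$. The Heintze-Karcher comparison \cite{HK78} now bounds the volume of the $r$-neighborhood of $M_i$ by $r\operatorname{area}(M_i)$. This is impossible, so every face has its index in $I$.

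There is a point $p'\in Z$ lying on all the faces. If $|I|<n$, take a point of the spine in the end. If $|I|=n$, follow an edge of $\cC$ inward from infinity; it must stop at a point lying on $n$ faces. The tangent cone at $p'$ is isometric to $\cC$, because the angles are constant. The Bishop-Gromov ratio $\vol B_r(p')/\vol(\cC\cap B_r)$ therefore tends to $1$ both as $r\to0$ and as $r\to\infty$. By the case of equality, $\exp_{p'}$ is an isometry from $\cC$ onto $(Z,\tilde g)$.
\end{proof}

\subsection{Proofs of Theorems}\label{proofs}

\begin{proof}[Proof of Theorem \ref{strict}]
Suppose that $Y(X,g)=Y_p$. Then $p\in\partial X$, since interior points have larger $Y_p$ than boundary points. Write $\cC=\cC_p$ and $S=S_p$.

We may assume that $X$ is orientable. Indeed, otherwise let $\widetilde X$ be the orientation cover, which again has constant non-obtuse angles. Given $u$ on $\widetilde X$, let $\bar u$ be the square root of the sum of $u^2$ over the fibers. Then $E(\bar u)\leq E(u)$ and $\|\bar u\|_q\geq\|u\|_q$, so $Y(\widetilde X)=Y_p$. By the orientable case $\widetilde X$ is a closed topological ball. But a ball has no free involution.

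Take a chart onto a neighborhood of $0$ in $\cC$, in which $g=g_E+O(|x|^k)$ for some integer $k\geq1$. Replace each linear coordinate $x_i=\langle x,\mu_i\rangle$ by $x_i/|dx_i|_g$. This preserves the order $k$, and makes $|dx_i|_g=1$ on $M_i$. Since the angles are constant,
\[
\gamma=g_E^{-1}-g^{-1}
\]
now vanishes on the conormal planes of the corners. In particular it is tame.

\emph{Step 1. If $2k\leq n-2$, then a change of chart and of conformal factor increases $k$.}

Let $\gamma_k$ be the part of $\gamma$ homogeneous of degree $k$, and let $A_r=\cC\cap\{r<|x|<2r\}$. Let $\cG(A_r)$ be the space of tensors $\Lie_Vg_E+\phi g_E$, where $\phi\in L^2(A_r)$ and $V\in H^1(A_r)$ is tangent to the faces of $\cC$. It is closed in $L^2$, by the trace-free Korn inequality, which holds on bounded Lipschitz domains when $n\geq3$ \cite{D06}.

Suppose first that $\gamma_k\in\cG(A_1)$. The third derivatives of a vector field $V$ are linear combinations of second derivatives of the trace-free part of $\Lie_Vg_E$, so $V$ is a polynomial. Taking homogeneous parts, we have $\gamma_k=\Lie_Vg_E+\phi g_E$, with $V$ of degree $k+1$ and tangent to the faces, and $\phi$ of degree $k$. Pulling back by the time-one flow of $-V$ and multiplying by $e^{-\phi}$ increases $k$, as required.

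So suppose that $\gamma_k\notin\cG(A_1)$. We will construct a function with Yamabe quotient less than $Y_p$. Let $0<\eps\ll\rho\ll1$. Constants $c,C$ are independent of both parameters, and $o(\cdot)$ refers to $\eps\to0$ with $\rho$ fixed. Identify $\cC\cup\{\infty\}$ with $S$ so that $g_0=4\eps^2(\eps^2+|x|^2)^{-2}g_E$. Define a metric $\bar g$ on $S$ by
\[
\bar g^{-1}=g_0^{-1}-h,
\]
where $h$ agrees with $\chi(|x|/\rho)\gamma$ as an endomorphism. Then $h$ is smooth and tame, and $\bar g$ is conformal to $g$ on $|x|\leq\rho$. Put
\[
s=\frac{\eps}{(\eps^2+|x|^2)^{1/2}},\qquad\omega=(\eps/s)^k\mathbf 1_{|x|\leq2\rho},\qquad\Lambda=\eps^{n-2}\int_\eps^1r^{2k+1-n}\,dr.
\]
The function $s$ is comparable to the $g_0$-distance from $\infty$, so Hardy's inequality holds on $H^1(S)$ with $s$ in place of $|x|$. Since $2k\leq n-2$, we have $\Lambda\to0$ and $\eps^{n-2}=o(\Lambda)$. With respect to $g_0$,
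\begin{equation}\label{bounds}
|h|+s|\nabla h|+s^2|\nabla^2h|\leq C\omega\leq C\rho,\qquad\int_S\frac{\omega^2}{s^2}+\int_{\partial S}\frac{\omega^2}{s}\leq C\Lambda.
\end{equation}
By the first line of \eqref{ell} and Hardy's inequality, $\|\ell_h\|^2\leq C\Lambda$. So the function $f$ of Proposition \ref{stab} satisfies $\|f\|_{H^1}^2\leq C\Lambda$.

We next bound $h^{TT}$ from below. As a space of endomorphisms, $\cG(A_r)$ is conformally invariant, so it contains the restriction of $h-h^{TT}$. By scaling, $r^{-n}\int_{A_r}|h^{TT}|^2dx\geq cr^{2k}$ for $2r\leq\rho$, provided $\rho$ is small. On $A_r$ with $r\geq\eps$, the measure $s^{-2}dv_{g_0}$ is comparable to $(\eps/r)^{n-2}r^{-n}dx$. Summing over dyadic $r\in[\eps,\rho/2]$, we obtain
\begin{equation}\label{lower}
\|h^{TT}\|_{H^1}^2\geq c\int_S\frac{|h^{TT}|^2}{s^2}\geq c\Lambda-o(\Lambda).
\end{equation}

Let $w=-\frac{n-2}4f$, $v=1+w$, and $\mathsf V=\int_S|v|^qdv_{\bar g}$. We expand $E_{\bar g}(v)-(n-1)(n-2)\mathsf V$ in $(h,w)$. For smooth positive $v$, this expression is $\mathcal F(v^{4/(n-2)}\bar g)$. So its linear part vanishes, and its quadratic part is $\frac12\big(B(h,h)-2\ell_h(f)+b(f,f)\big)$. By continuity these identities hold for $w\in H^1$. By \eqref{bounds}, the terms of higher order are bounded by
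\[
C\rho\Big(\int_S\Big(|dw|^2+\frac{\omega^2+w^2}{s^2}\Big)+\int_{\partial S}\frac{\omega^2+w^2}s\Big)+C\int_S\big(|w|^q+|w|^{\min(3,q)}\big),
\]
which is at most $C\rho\Lambda+o(\Lambda)$. The linear part of $\mathsf V$ is $\frac12\int\tr(h-fg_0)=0$, so $\mathsf V=\vol(S)+O(\Lambda)$. The derivative of $Y_pt^{2/q}$ at $t=\vol(S)$ is $(n-1)(n-2)$, and $E_{g_0}(1)=Y_p\vol(S)^{2/q}$. Proposition \ref{stab} and \eqref{lower} therefore give
\begin{equation}\label{gain}
E_{\bar g}(v)-Y_p\mathsf V^{2/q}\leq(-c+C\rho+o(1))\Lambda.
\end{equation}

It remains to localize $v$. Choose radial functions $\psi_1,\psi_2$, independent of $\eps$, with $\psi_1^2+\psi_2^2=1$. We take $\psi_1$ supported in $|x|<\rho$ and equal to $1$ near $0$, with $|x||\partial\psi_j|\leq\rho$. Then $|d\psi_j|_{\bar g}\leq C\rho/s$ for small $\eps$. By \eqref{bounds} and Hardy's inequality, $E_{\bar g}$ is positive definite for small $\rho$. Hence
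\[
E_{\bar g}(\psi_1v)\leq E_{\bar g}(v)+a\int_S\big(|d\psi_1|^2+|d\psi_2|^2\big)v^2\,dv_{\bar g}\leq E_{\bar g}(v)+C\rho^2\Lambda+o(\Lambda),
\]
where we used $\eps^{n-2}=o(\Lambda)$. Also $\int|\psi_1v|^qdv_{\bar g}\geq\mathsf V-o(\Lambda)$, since $q>2$. Choose $\rho$ small, and then $\eps$ small. By \eqref{gain}, the Yamabe quotient of $\psi_1v$ is less than $Y_p$. This function is supported where $\bar g$ is conformal to $g$, so we have contradicted $Y(X,g)=Y_p$.

\emph{Step 2. The case $2k>n-2$.}

By Step 1, we may now assume this inequality. Let $Z=X\setminus\{p\}$, with a conformal metric $\hat g$ equal to $|x|^{-4}g$ near $p$. In the coordinates $z=x/|x|^2$, it has the asymptotics required in the definition of $\cM$; we again write $\gamma=g_E^{-1}-\hat g^{-1}$. By conformal invariance,
\[
\mathcal J_{\hat g}(u):=E_{\hat g}(u)-Y_p\|u\|_q^2\geq0\qquad\text{for }u\in\cD.
\]
Thus $E_{\hat g}$ is positive definite. It is a compact perturbation of $a\|du\|_{L^2}^2$, so it is coercive. We show that $\cM(\hat g)\geq0$.

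Fix $v\in C_c^\infty(Z)$, and let $\varphi_\lambda=(1+|z|^2/\lambda^2)^{-(n-2)/2}$. Using a fixed cutoff, choose $u_\lambda\in\cD$ equal to $\varphi_\lambda$ for $|z|\geq r_0$, with $u_\lambda\to1+v$ smoothly on compact sets as $\lambda\to\infty$. Put $\mathsf V_\lambda=\int_{\cC}\varphi_\lambda^q\,dz=c\lambda^n$, so that $E_{g_E}(\varphi_\lambda)=Y_p\mathsf V_\lambda^{2/q}$. For $g'=\hat g$ or $\hat g_r$, let $D=\int|u_\lambda|^qdv_{g'}-\mathsf V_\lambda$. As $2k>n-2$, we have $\int_{|z|>1}|z|^{-2k}\varphi_\lambda^q=o(\lambda^2)$, and Cauchy-Schwarz gives $D^2=o(\lambda^{n+2})$. Hence
\begin{equation}\label{J}
\mathcal J_{g'}(u_\lambda)=E_{g'}(u_\lambda)-E_{g_E}(\varphi_\lambda)-\kappa_\lambda D+o(1),\qquad\kappa_\lambda=\tfrac2qY_p\mathsf V_\lambda^{-2/n}=c\lambda^{-2}.
\end{equation}
The metric $\hat g_r$ is Euclidean outside a compact set, so \eqref{J} shows that $\mathcal J_{\hat g_r}(u_\lambda)\to E_{\hat g_r}(1+v)$.

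Now compare the right sides of \eqref{J} for $\hat g$ and $\hat g_r$, where $r\geq r_0$. The part of the difference linear in $\gamma$ is a first variation of a rescaling of $\mathcal F$, at the round metric $\varphi_\lambda^{4/(n-2)}g_E$, in the tame direction $(1-\chi(|z|/r))\gamma$. The integrals converge absolutely, so this part vanishes by \eqref{first} and a cutoff at infinity. The rest is $O(r^{n-2-2k})$ uniformly in $\lambda$, because $\varphi_\lambda\leq1$ and $|d\varphi_\lambda|^2+\kappa_\lambda\varphi_\lambda^q\leq C|z|^{-2}$. Letting $\lambda\to\infty$, we get
\[
E_{\hat g_r}(1+v)\geq-Cr^{n-2-2k}.
\]
Letting $r\to\infty$ gives $\cM(\hat g)\geq0$.

By Propositions \ref{pmt} and \ref{rigid}, there is a conformal diffeomorphism $X\setminus\{p\}\to\cC$. It extends to a homeomorphism $X\to S$. The Weyl and Cotton tensors of $g$ vanish at $p$ by continuity, so a simply connected neighborhood of $p$ has a developing map that is smooth up to the corners. By Liouville's theorem, our homeomorphism is this map followed by a M\"obius transformation. It is therefore a conformal diffeomorphism at $p$ as well.
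\end{proof}

\begin{proof}[Proof of Theorem \ref{exist}]
If $X$ is conformal to some $S_p$, the round metric is a minimizer. Otherwise, Theorem \ref{strict} gives $Y(X,g)<Y_*:=\min_pY_p$; the minimum is over finitely many values. We then argue as in \cite{A76,ACM14}. A partition of unity and the Sobolev inequalities on the cones $\cC_p$ give, for each $\eps>0$,
\[
(Y_*-\eps)\|u\|_q^2\leq a\|du\|_{L^2}^2+C_\eps\|u\|_{L^2}^2.
\]
Let $u_j\geq0$ be a minimizing sequence with $\|u_j\|_q=1$ and weak limit $u$, and put $t=\|u\|_q^q$. The zeroth-order terms of $E_g$ are compact. So the Brezis-Lieb lemma gives
\[
Y(X,g)\geq E_g(u)+Y_*(1-t)^{2/q}\geq Y(X,g)t^{2/q}+Y_*(1-t)^{2/q}.
\]
Since $Y_*>\max(Y(X,g),0)$, this forces $t=1$. Thus $u$ is a minimizer. It solves \eqref{yam}, and so has the stated regularity.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sharp}]
The example is an inverted truncated cone. We rule out solutions by Obata's identity \cite{O71}, as Viaclovsky \cite{V10} did for orbifolds.

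Let $e\in\R^n$ be a unit vector, and let $v_1,\dots,v_n$ be the unit vectors to the vertices of a regular simplex centered at $0$ in $e^\perp$. For small $\alpha\in(0,\eps)$, put $\mu_i=(\cos\alpha)v_i+(\sin\alpha)e$. These are the normals of a non-obtuse cone $\cC$, on which $\langle y,e\rangle\geq c|y|$. Define
\[
X=\{y\in\cC:|y|^2\leq\langle y,e\rangle\}.
\]
This is a convex simplex with $n$ flat faces and one spherical face. The inversion $x=y/|y|^2$ takes $X\setminus\{0\}$ to the polyhedron
\[
P=\{x\in\cC:\langle x,e\rangle\geq1\}.
\]
So the angles along the spherical face all equal $\pi/2+\alpha$, and the others are constant and acute.

Suppose that $u$ is a positive weak solution of \eqref{yam} on $X$, and let $w(x)=|x|^{2-n}u(x/|x|^2)$. Then $w$ solves $-a\Delta w=\kappa w^{q-1}$ on $P$ with the Neumann condition. It lies in $H^2_{\rm loc}(P)$, has finite Dirichlet energy, and is comparable to $|x|^{2-n}$. Put $\sigma=w^{-2/(n-2)}$, and let $\mathring\nabla^2\sigma$ be its trace-free Hessian. The metric $\sigma^{-2}g_E$ has constant scalar curvature, so the Bianchi identity gives
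\[
\dv\big(\sigma^{1-n}\mathring\nabla^2\sigma(\nabla\sigma)\big)=\sigma^{1-n}|\mathring\nabla^2\sigma|^2.
\]
The vector field on the left is tangent to the faces of $P$, since they are flat and $\mu(\sigma)=0$. With $\eta=\eta_\delta\chi(|x|/r)$, it follows that
\[
\int_P\eta^2\sigma^{1-n}|\mathring\nabla^2\sigma|^2\leq4\int_P|d\eta|^2\sigma^{1-n}|d\sigma|^2=C\int_P|d\eta|^2\sigma|dw|^2.
\]
Let $\delta\to0$, using \eqref{cut} for $dw$. As $\sigma\leq C|x|^2$, the right side is then at most $C\int_{|x|>r}|dw|^2$, which tends to zero as $r\to\infty$.

Thus $\mathring\nabla^2\sigma=0$. Since $\sigma$ grows quadratically, $\sigma=c_1|x-x_0|^2+c_2$ with $c_1>0$. The Neumann condition puts $x_0$ on the hyperplane of every face of $P$. But the $n$ faces of $\cC$ force $x_0=0$, while the last face requires $\langle x_0,e\rangle=1$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{gursky}]
Since $\mathcal T$ is conformally invariant, we may assume that the faces are totally geodesic for $g$. Then $\Sigma$ is totally geodesic too, and the formulas of \cite{M20} reduce to $T=-\frac1{12}\mu(R)$ and $U=(\pi-\theta)K$, where $K$ is the Gaussian curvature of $\Sigma$. As $6Q=-\Delta R+R^2-3|\Ric|^2$, we find
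\[
\mathcal T-2\pi(\pi-\theta)\chi(\Sigma)=\int_X\Big(\frac{R^2}{48}-\frac{|\mathring{\Ric}|^2}4\Big)dv_g.
\]

Let $e^{2\varphi}g$ be the minimizer from Theorem \ref{exist}. Then $\varphi$ is bounded, satisfies the Neumann condition, and lies in $H^2\subset W^{1,4}$. Under this conformal change, the integrand above, including its volume form, changes by a divergence. The vector field in that divergence is a linear combination of
\[
\Ric(\nabla\varphi),\quad R\nabla\varphi,\quad\nabla^2\varphi(\nabla\varphi),\quad(\Delta\varphi)\nabla\varphi,\quad|d\varphi|^2\nabla\varphi.
\]
Each is tangent to the faces, the first by the Codazzi equation. By \eqref{cut} applied to $d\varphi$, the divergence integrates to zero. So we may evaluate the integral in the minimizer. For $p\in\Sigma$, it is therefore at most
\[
\frac{Y(X,g)^2}{48}\leq\frac{Y_p^2}{48}=3\vol(S_p)=4\pi\theta.
\]
Equality forces $Y(X,g)=Y_p$, and then $X$ is conformal to the lune by Theorem \ref{strict}. Conversely, the lune gives equality.
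\end{proof}

\end{document}
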